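# Martingale dimension of Sierpinski carpets with small holes: a sharp dichotomy without symmetry

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study Sierpinski carpets in $\mathbb R^d$, $d\ge2$, obtained by cutting each cell of generation $n-1$ into $\ell_n^d$ cubes and removing one small box. Neither symmetry nor self-similarity is assumed. When all $\ell_n$ are large, the reflecting Brownian motions on the approximating domains have subsequential limits with sub-Gaussian heat kernel estimates. We determine the martingale dimension of every such limit. It is $d$ if $\sum_n\ell_n^{-d}<\infty$, and it is one otherwise. In the first case the energy measures are absolutely continuous with respect to the natural measure, and in the second case they are singular.

## 1. Introduction

The martingale dimension of a diffusion, which goes back to Motoo and Watanabe [MW], is the number of martingales needed to represent all martingale additive functionals as stochastic integrals. Hino [H10] identified it with the *index* of the associated Dirichlet form, the largest rank of a matrix of energy densities. For a uniformly elliptic diffusion on $\mathbb R^d$ it equals $d$. Kusuoka [Ku] found that it equals one on Sierpinski gaskets of every dimension, and this was extended to post-critically finite fractals in [H08, H13].

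The corresponding problem for Sierpinski carpets was raised in [H10]. Hino [H13] proved that the index of a generalized Sierpinski carpet is at most its spectral dimension $d_s$. Finiteness and bounds of this type without self-similarity are due to Eriksson-Bique and Murugan [EM1] and to Chen and Murugan [CM]. These bounds determine the index only when $d_s<2$. Spaces of Laakso type have index one and arbitrarily large spectral dimension [Mu], but for carpets the value is listed as an open question in [EM2]. At the other extreme are the non-self-similar planar carpets of Mackay, Tyson and Wildrick [MTW]. When they have positive area they support a Poincaré inequality, and the ordinary Dirichlet integral has index two (see [HT]).

In this article we locate the transition between these two behaviours, in every dimension. We consider carpets in which one small box is removed from each cell. Its shape, position and relative size may change arbitrarily from one generation to the next. The index is $d$ when the carpet has positive Lebesgue measure, and it is one as soon as that measure vanishes. No intermediate value occurs.

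For instance, let $\ell_n\sim n^\gamma$ with $\gamma>0$. The volume and time scales are then $r^{d+o(1)}$ and $r^{2+o(1)}$, so the Hausdorff, walk and spectral dimensions are those of $\mathbb R^d$. Nevertheless the martingale dimension is $d$ for $\gamma>1/d$ and one for $\gamma\le1/d$. The singularity of the energy measures in the latter case lies outside the range of the criterion of Kajino and Murugan [KM1].

The reason for the threshold is that a current speeds up beside an obstacle and slows down in front of it. Two orthogonal currents therefore have different energy densities near a hole, on a fraction $\ell_n^{-d}$ of the cell. The normalized energy matrices form a bounded martingale, as in [Ku]. As long as it stays away from rank one, its quadratic variation grows like $\sum\ell_n^{-d}$.

We must also construct the diffusions, because the method of Barlow and Bass [BB] depends on reflection symmetry. We use iterated homogenization, in the spirit of Ben Arous and Owhadi [BO], together with compactness arguments of the type introduced by Avellaneda and Lin [AL]. Symmetry is replaced by the tendency of holes to restore isotropy. For the planar carpet that phenomenon was studied in [BHHW, CCQ].

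The method is perturbative. It requires $\ell_n\ge\ell_0$ for a constant that we do not compute, and it gives nothing for small bases such as $\ell_n=3$. We also do not prove that the limit diffusion is unique; the results hold for every subsequential limit.

Section 2 contains the setting and the main theorem. Section 3 treats a single hole in Euclidean space. The diffusions are constructed in Section 4, and their index is determined in the last section.

## 2. Sierpinski carpets with small holes

Fix integers $d\ge2$ and $b\ge1$, and put $Q_0=[0,1]^d$. A *box* is an open axis-parallel box with integer vertices and with sides of length at most $b$. A *generator* is a pair $g=(\ell,T)$, where $\ell\in\mathbb N$ and $T\subset[\ell/4,3\ell/4]^d$ is a box.

For a finite list $\mathbf g=(g_1,\dots,g_N)$ of generators, let $\mathbf g'=(g_2,\dots,g_N)$. Define closed $\mathbb Z^d$-periodic sets by
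$$\Omega(\emptyset)=\mathbb R^d,\qquad \Omega(\mathbf g)=\ell_1^{-1}\bigl(\Omega(\mathbf g')\setminus(T_1+\ell_1\mathbb Z^d)\bigr).$$
Put $L_n=\ell_1\cdots\ell_n$. An *$n$-cell* is a closed cube of the grid $L_n^{-1}\mathbb Z^d$ contained in $\Omega(g_1,\dots,g_n)$.

For a symmetric matrix $B$ we write $B[\xi]=\xi\cdot B\xi$. The effective conductivity $A$ of $\Omega=\Omega(\mathbf g)$ is given by
$$A[\xi]=\min\Bigl\{\int_{\Omega\cap Q_0}|\xi+\nabla\chi|^2dx:\ \chi\text{ is }\mathbb Z^d\text{-periodic}\Bigr\}.$$
Let $\sigma>0$ be its smallest eigenvalue, and let $\theta=|\Omega\cap Q_0|$. On $\Omega$ we use the measures
$$dm=\theta^{-1}dx,\qquad d\nu_{f,h}=\sigma^{-1}\nabla f\cdot\nabla h\,dx .$$
We write $\nu_f=\nu_{f,f}$, and $\nu_f=\sum_i\nu_{f_i}$ for vector-valued $f$. The $m$-average of $f$ on $U$ is denoted by $f_U$.

Now take an infinite sequence of generators, and set
$$K_N=Q_0\cap\Omega(g_1,\dots,g_N),\qquad K=\bigcap_NK_N .$$
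Denote the above measures on $K_N$ by $m^N$ and $\nu^N$. The form $\frac12\nu^N_f(K_N)$, $f\in H^1(K_N)$, on $L^2(m^N)$ defines a reflecting Brownian motion run at a constant speed. Let $p^N_t$ be its heat kernel. The measures $m^N$ converge weakly to the probability measure $\mu$ on $K$ that gives equal mass to all $n$-cells in $Q_0$. Since $|K|=\prod(1-|T_n|\ell_n^{-d})$, we have $|K|>0$ exactly when $\sum\ell_n^{-d}<\infty$.

We recall the definitions from [H10]. Let $(\mathcal E,\mathcal F)$ be a strongly local regular Dirichlet form. Its energy measures are determined by $\int\varphi\,d\nu_f=2\mathcal E(f\varphi,f)-\mathcal E(\varphi,f^2)$. A measure $\nu$ is *minimal energy-dominant* if its null sets are exactly the sets that are null for every $\nu_f$. If $\{f_i\}$ spans a dense subspace of $\mathcal F$, the *pointwise index* is
$$\sup_k\ \operatorname{rank}\,\bigl(d\nu_{f_i,f_j}/d\nu\bigr)_{i,j=1}^k .$$
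It is at least one $\nu$-a.e. Its essential supremum, the *index*, equals the martingale dimension [H10, Propositions 2.10, 2.11 and Theorem 3.4].

Let $V(x,r)$ be the measure of the Euclidean ball $B(x,r)$. A heat kernel satisfies $\mathrm{HK}(\Psi)$ if
$$p_t(x,y)\le\frac{C}{V(x,\Psi^{-1}(t))}\exp\Bigl(-c\sup_{r>0}\Bigl\{\frac{c|x-y|}r-\frac t{\Psi(r)}\Bigr\}\Bigr)$$
and if $p_t(x,y)\ge c/V(x,\Psi^{-1}(t))$ whenever $|x-y|\le c\Psi^{-1}(t)$. Here $\Psi$ may be replaced by any comparable increasing homeomorphism of $(0,\infty)$.

**Theorem 2.1.** *There is $\ell_0=\ell_0(d,b)$ such that the following hold for every sequence of generators with $\ell_n\ge\ell_0$ for all $n$.*

1. *Every subsequence of $\{p^N\}$ has a further subsequence that converges locally uniformly on $(0,\infty)\times K\times K$. Each limit is the heat kernel of a strongly local regular Dirichlet form $(\mathcal E,\mathcal F)$ on $L^2(K,\mu)$. It satisfies $\mathrm{HK}(\Psi)$, where*
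$$\Psi(r)=r^2\prod_{j\le n}\bigl(1+O(\ell_j^{-d})\bigr)\quad\text{for }L_n^{-1}\le r<L_{n-1}^{-1}.$$
2. *If $\sum\ell_n^{-d}=\infty$, every such form has index one, and $\nu_f\perp\mu$ for all $f\in\mathcal F$.*
3. *If $\sum\ell_n^{-d}<\infty$, then $\mu$ is a minimal energy-dominant measure for every such form, and the pointwise index is $d$ almost everywhere.*

The proof uses the following known characterization of heat kernel estimates. See [BBK] and [GHL, Theorem 1.2], and [KM2, Section 4] for spaces that may be bounded. The last assertion is [KM1, Theorem 2.13(b)].

**Theorem 2.2.** *Let $X\subset\mathbb R^d$ be closed and quasiconvex, with a doubling measure $m$ and a strongly local regular Dirichlet form. Suppose that*
$$C^{-1}(R/r)^{3/2}\le\Psi(R)/\Psi(r)\le C(R/r)^{5/2}\qquad(r\le R).$$
*Then $\mathrm{HK}(\Psi)$ is equivalent to the following two conditions together.*

* *(PI) $\int_{B(x,r)}(f-f_{B(x,r)})^2dm\le C\Psi(r)\,\nu_f(B(x,Cr))$.*
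* *(CS) For each annulus $U=B(x,R+r)\setminus B(x,R)$ there is a function $\varphi$ with values in $[0,1]$, equal to $1$ on $B(x,R)$ and to $0$ outside $B(x,R+r)$, such that for all $f$*
$$\int f^2d\nu_\varphi\le C\nu_f(U)+C\Psi(r)^{-1}\int_Uf^2dm .$$

*Under these conditions the heat kernel is Hölder continuous for positive times. Moreover, every $u$ that is harmonic in $B(x,2r)$ satisfies, for $s\le r$,*
$$\sup_{B(x,r)}u^2+\frac{\Psi(r)\,\nu_u(B(x,r))}{V(x,r)}\le\frac C{V(x,r)}\int_{B(x,2r)}u^2dm,\qquad \operatorname*{osc}_{B(x,s)}u\le C\Bigl(\frac sr\Bigr)^\alpha\operatorname*{osc}_{B(x,r)}u.\tag{2.1}$$
*All constants, including $\alpha>0$, depend only on those in the hypotheses. If in addition $\Psi(r)\asymp r^2$, then $m$ is minimal energy-dominant.*

Throughout, "harmonic" refers to the Dirichlet form. It therefore includes the Neumann condition on the boundary of the state space.

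## 3. Harmonic functions outside a box

Let $T$ be a box, $\mathbf n$ its outer normal, and $T^c=\mathbb R^d\setminus\overline T$. Consider functions on $T^c$ with square integrable gradient, modulo constants. They form a Hilbert space in which the restrictions of $C_c^\infty(\mathbb R^d)$ are dense. For $\eta\in\mathbb R^d$, the functional $\varphi\mapsto\int_{\partial T}\varphi\,\eta\cdot\mathbf n$ is bounded on this space.

Hence, for a positive definite matrix $B$ and $\xi\in\mathbb R^d$, there is a unique element $w_\xi$ such that
$$\int_{T^c}B(\xi+\nabla w_\xi)\cdot\nabla\varphi\,dx=0\qquad\text{for all }\varphi\in C_c^\infty(\mathbb R^d).$$
Its energy is
$$q_B(\xi):=\int_{T^c}B[\nabla w_\xi]=\int_{\partial T}w_\xi\,B\xi\cdot\mathbf n=\sup_\varphi\Bigl\{2\int_{\partial T}\varphi\,B\xi\cdot\mathbf n-\int_{T^c}B[\nabla\varphi]\Bigr\}.\tag{3.1}$$

The first lemma says that, in a very anisotropic medium, a hole obstructs the best conducting direction relatively more than the worst one.

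**Lemma 3.1.** *There is $\kappa=\kappa(d,b)>1$ with the following property. If $I\le B\le\kappa I$, and $\xi,\zeta$ are unit vectors with $B\xi=\kappa\xi$ and $B\zeta=\zeta$, then $q_B(\xi)>\kappa\,q_B(\zeta)$.*

*Proof.* Up to translation there are finitely many boxes, so we may fix $T$. Since $B/\kappa\le I$, the last formula in (3.1) gives $q_B(\xi)/\kappa\ge q_I(\xi)\ge c>0$.

On the other hand, $B\ge I+(\kappa-1)\xi\otimes\xi$. Thus $w=w_\zeta$ satisfies
$$\|\nabla w\|_2^2+(\kappa-1)\|\xi\cdot\nabla w\|_2^2\le q_B(\zeta)=\int_{\partial T}w\,\zeta\cdot\mathbf n\le C\|\nabla w\|_2 .$$
Let $\kappa\to\infty$ along a sequence for which $\xi$ and $\zeta$ converge and $w$ converges weakly. The limits satisfy $\xi\cdot\nabla w=0$.

Since $T$ is convex, each line parallel to $\xi$ meets $T^c$ in half-lines or in a full line. The field $\nabla w$ is constant along these and square integrable, so it vanishes. Therefore $q_B(\zeta)\to0$ as $\kappa\to\infty$, uniformly in $B,\xi,\zeta$. ∎

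We fix this $\kappa$ from now on.

**Lemma 3.2.** *Suppose that $\xi_i\cdot B\xi_j=\delta_{ij}$ for $i,j\in\{1,2\}$. Then there is a unit grid cube $S\subset T^c$ such that*
$$\int_SB[\xi_1+\nabla w_{\xi_1}]\,dx>1>\int_SB[\xi_2+\nabla w_{\xi_2}]\,dx .$$

*Proof.* After a linear change of variables we may assume $B=I$, with $T$ a parallelepiped. The function $w_i=w_{\xi_i}$ is harmonic, has finite energy, and has zero total flux. Its expansion at infinity is therefore
$$w_i=\text{const}+\frac{a_i\cdot x}{|x|^d}+O(|x|^{-d}),$$
and this may be differentiated termwise.

Apply Green's identity to $w_i$ and $\xi_i\cdot x$ between $\partial T$ and a large sphere. Using $\partial_{\mathbf n}w_i=-\xi_i\cdot\mathbf n$, we get
$$|\mathbb S^{d-1}|\;a_i\cdot\xi_i=|T|+q_I(\xi_i)>0 .$$
With $\omega=x/|x|$, the expansion gives
$$|\xi_i+\nabla w_i|^2=1+2|x|^{-d}\bigl\{a_i\cdot\xi_i-d\,(a_i\cdot\omega)(\xi_i\cdot\omega)\bigr\}+O(|x|^{-d-1}).$$
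At $\omega=\xi_2$ the bracket equals $a_1\cdot\xi_1>0$ for $i=1$, and $(1-d)\,a_2\cdot\xi_2<0$ for $i=2$. Any sufficiently distant grid cube that meets the ray in the direction $\xi_2$ has the required property. ∎

## 4. Construction of the diffusion processes

In this section all generators have $\ell$ larger than a constant depending on $d$ and $b$. The letter $C$ denotes constants that depend only on $d$ and $b$. A prime marks objects associated with $\mathbf g'$.

For a list $\mathbf g$ put $B=A/\sigma$, so that $B\ge I$. Let $\Phi:\Omega\to\mathbb R^d$ be the harmonic map for which $\Phi-x$ is periodic with mean zero. Then $\nu_{\xi\cdot\Phi}(Q_0)=B[\xi]$.

**Definition 4.1.** A list $\mathbf g$ is *controlled* if the following hold.

* (C1) $B\le\kappa I$. If $\mathbf g$ is nonempty, also $\sigma'/2\le\sigma\le\sigma'$.
* (C2) $\int_U(f-f_U)^2dm\le\nu_f(U)$ whenever $U$ is a $0$-cell or the union of two $0$-cells with a common face.
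* (C3) $|\Phi(x)-x|\le1$ on $\Omega$.
* (C4) $\int_{Q_0}f^2d\nu_\Phi\le\nu_f(Q_0)+9d\kappa\int_{Q_0}f^2dm$.

Here $f$ ranges over $H^1$ of the relevant part of $\Omega$. The list is *fully controlled* if all its tails $(g_{n+1},\dots,g_N)$, $0\le n\le N$, are controlled.

The empty list is controlled. The main step of the construction is the following.

**Proposition 4.2.** *If all $\ell_n$ exceed a constant depending only on $d$ and $b$, then $\mathbf g$ is fully controlled.*

We need several lemmas. Let $\sigma_n,\theta_n$ belong to the tail $(g_{n+1},\dots,g_N)$, and put $\tau_n=\sigma_0\theta_n/(\theta_0\sigma_n)$. Let $n(r)$ be the least $n\in\{0,\dots,N\}$ with $L_n^{-1}\le r$, or $N$ if there is none. Define
$$\Psi(r)=\tau_{n(r)}r^2.$$

**Lemma 4.3.** *Let $\mathbf g$ be fully controlled. Let $X$ be $\Omega$, or $\Omega\cap Q_0$, or $\Omega\setminus T$ for a box $T$. Then $X$ satisfies the hypotheses of Theorem 2.2, including (PI) and (CS), with constants depending only on $d$ and $b$.*

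*Proof.* By (C1), $\tau_n/\tau_{n-1}\in[1/2,2]$, which gives the bounds on $\Psi$. The holes are disjoint and have bounded eccentricity, and their boundaries lie in $X$. Hence a segment can be diverted around them at the cost of a bounded factor in length. Counting cells gives $V(x,r)\asymp(\theta_{n(r)}/\theta_0)\,r^d$ for $r\le\operatorname{diam}X$, so $m$ is doubling.

For (PI), take $n=n(100dr)$. Distinct holes of generation at most $n$ are at least $L_{n-1}^{-1}/4$ apart. Here the removed set $T$ or $\mathbb R^d\setminus Q_0$ counts as a hole of generation zero. So near $B(x,r)$ the graph of $n$-cells has one of two forms:

* a rectangular part of $\mathbb Z^d$;
* $\mathbb Z^d$ minus one rectangular block, whose sides are either all at most $b$ or all larger than the ball.

These graphs satisfy the usual weak discrete Poincaré inequality. By (C2) for the $n$-th tail, the Poincaré constant of one $n$-cell, or of two adjacent ones, is at most $\tau_nL_n^{-2}$. Applying the discrete inequality to the cell averages of $f$ gives (PI). If $r$ is below the scale $L_N^{-1}$, we use instead the Euclidean inequality on the corresponding domains.

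For (CS), take $n=n(r/20d)$. Let $\Phi_n=L_n^{-1}\Phi^{(n)}(L_n\,\cdot)$, where $\Phi^{(n)}$ belongs to the $n$-th tail. By (C3) and (C4), $|\Phi_n-x|\le L_n^{-1}$, and on every $n$-cell $Q$
$$\int_Qf^2d\nu_{\Phi_n}\le L_n^{-2}\nu_f(Q)+C\tau_n^{-1}\int_Qf^2dm .$$
Let $\eta$ be a $3/r$-Lipschitz cutoff function between $B(x,R+r/3)$ and $B(x,R+2r/3)$. Then $\varphi=\eta(\Phi_n)$ satisfies (CS), because the $n$-cells on which it is nonconstant lie in the annulus. If $n=N$, then $\Phi_N=x$ and the estimate is immediate. ∎

The next lemma uses lattice differences, as in Moser and Struwe [MS].

**Lemma 4.4.** *Let $\mathbf g$ be fully controlled and let $S$ be a $0$-cell. Let $u$ be harmonic in $\Omega\cap W$, where $W$ is the open cube of side $R\ge1$ concentric with $S$. Put $e=R^{-d}\nu_u(W)$. Then*
$$\nu_u(S)\le Ce,\qquad \min_\xi\nu_{u-\xi\cdot\Phi}(S)\le CR^{-2}e .$$

*Proof.* We may assume that $R$ is large. Let $W_\rho$ be the concentric cube of side $\rho$. The differences $D_iu=u(\cdot+e_i)-u$ are harmonic. By (C2), $\int_Q|D_iu|^2dm\le2\nu_u(Q\cup(Q+e_i))$ for each $0$-cell $Q$. Hence (2.1) gives
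$$|D_iu|^2\le Ce\ \text{ on }W_{R/4},\qquad \nu_{D_iu}(W_{R/8})\le CR^{d-2}e .$$
The same argument applied to $D_iu$ gives $|D_jD_iu|^2\le CR^{-2}e$ on $W_{R/32}$.

For a harmonic function $v$ and $\rho\ge2$, the Hölder estimate gives a constant $C_1$ such that
$$\operatorname*{osc}_{W_\rho}v\le\tfrac12\operatorname*{osc}_{W_{C_1\rho}}v\le\tfrac12\operatorname*{osc}_{W_\rho}v+C\rho\max_i\sup_{W_{C_1\rho}}|D_iv| .$$
Thus the oscillation of $v$ is bounded by its lattice differences on a larger cube.

Apply this first to $v=D_iu$ with $\rho=4C_1$. We obtain $\xi$ with $|\xi|^2\le Ce$ and $|D_iu-\xi_i|^2\le CR^{-2}e$ on $W_{4C_1}$. Then apply it to $v=u-\xi\cdot\Phi$ with $\rho=4$, noting that $D_iv=D_iu-\xi_i$. The energy estimate in (2.1) finishes the proof. ∎

We next compare harmonic functions with and without a hole. Let $\mathbf g$ be fully controlled and let $T$ be a box. There is a neighbourhood $T^*$ of $T$, of diameter at most $C$, with the following property. Every $f$ of locally finite energy on $\Omega\setminus T$ has a modification $\hat f$ on $\Omega$ such that
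$$\hat f=f\ \text{ off }T^*,\qquad \nu_{\hat f}(T^*)\le C\nu_f(T^*\setminus T).\tag{4.1}$$
Indeed, put $\hat f=c+(1-\varphi)(f-c)$, where $\varphi$ is a cutoff function from (CS) equal to one near $T$, and $c$ is a local average of $f$. Then (4.1) follows from (CS) and (PI) on $\Omega\setminus T$.

**Lemma 4.5.** *Let $W\supset T^*$ be a cube or a torus $\mathbb R^d/\ell\mathbb Z^d$. Let $u_0$ be harmonic in $\Omega\cap W$, and let $u$ be harmonic in $(\Omega\setminus T)\cap W$. On a cube, assume that $w=u-u_0$ vanishes on $\partial W$. On a torus, assume that $w$ and $\nabla u_0$ are periodic. Then*
$$\nu_w(W\setminus T)=-\nu_{u_0,w}(W\setminus T)\le C\nu_{u_0}(T^*).$$

*Proof.* Testing the equation for $u$ with $w$ gives the equality. Testing the equation for $u_0$ with $\hat w$ gives
$$-\nu_{u_0,w}(W\setminus T)=\nu_{u_0,\hat w}(T^*)-\nu_{u_0,w}(T^*\setminus T).$$
By (4.1), the right-hand side is at most $C\nu_{u_0}(T^*)^{1/2}\nu_w(W\setminus T)^{1/2}$. ∎

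We now pass from $\mathbf g'$ to $\mathbf g$. Write $g_1=(\ell,T)$ and $\tilde\Phi=\ell^{-1}\Phi'(\ell\,\cdot)$.

**Lemma 4.6.** *Suppose that $\mathbf g'$ is fully controlled. Then*
$$0\le B'-A/\sigma'\le C\ell^{-d}I,\qquad \nu_{\Phi-\tilde\Phi}(Q_0)\le C\ell^{-d},\qquad|\Phi-x|\le C\ell^{-1/2}.\tag{4.2}$$
*For $1$-cells $S_1,S_2$ with a common face,*
$$\int_{S_1}(f-f_{S_1})^2d(m+\nu_\Phi)\le C\ell^{-2}\nu_f(S_1),\qquad|f_{S_1}-f_{S_2}|^2\le C\ell^{d-2}\nu_f(S_1\cup S_2).\tag{4.3}$$
*Moreover, (C3), (C4) and the second part of (C1) hold when $\ell$ is large.*

*Proof.* Let $|\xi|=1$. Apply Lemma 4.5 on $\Omega'$, with $W=\mathbb R^d/\ell\mathbb Z^d$ and
$$u=\ell\,\xi\cdot\Phi(\cdot/\ell),\qquad u_0=\xi\cdot\Phi',\qquad w=u-u_0.\tag{4.4}$$
We get $\nu'_w(W\setminus T)\le C$ and
$$A[\xi]/\sigma'=B'[\xi]-\ell^{-d}\bigl(|T|\,B'[\xi]+\nu'_w(W\setminus T)\bigr).\tag{4.5}$$
This proves the first two estimates in (4.2). In particular $1-C\ell^{-d}\le\sigma/\sigma'\le1$.

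The energy of $u$ on every unit cell is at most $C$. By (PI) and (2.1), so is its oscillation. By (C2), the squared differences of the averages of $w$ over adjacent unit cells of $W\setminus T$ have sum at most $C$. Any two such cells are joined by a simple path of length at most $C\ell$. Hence $\operatorname{osc}w\le C\ell^{1/2}$, which gives the third estimate in (4.2).

Apart from the term containing $\nu_\Phi$, (4.3) is a rescaling of (C2) for $\mathbf g'$. For that term it suffices to prove
$$\int_Q(f-f_Q)^2d\nu'_u\le C\nu'_f(Q)$$
for each unit cell $Q$ of $W\setminus T$. By (2.1),
$$\nu'_u(B(x,r))\le Cr^{2\alpha}V'(x,r)/\Psi'(r)\qquad(x\in\Omega'\cap Q,\ r\le C).$$
Let $f_r(x)$ be the average of $f$ on $B(x,r)\cap Q$. Then (PI) on $\Omega'\cap Q$ and Fubini's theorem give
$$\int_Q|f_r-f_{r/2}|^2d\nu'_u\le Cr^{2\alpha}\nu'_f(Q).$$
Summing the square roots over $r=2^{1-j}\sqrt d$, $j\ge0$, proves the claim.

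It remains to check (C4). Each $1$-cell $S$ satisfies $\nu_{\tilde\Phi}(S)\le2d\kappa\,m(S)$. From (4.2) and (4.3),
$$\int_{Q_0}f^2d\nu_\Phi\le8d\kappa\int_{Q_0}f^2dm+C\ell^{-d}\max_Sf_S^2+C\ell^{-2}\nu_f(Q_0).$$
Chaining along a simple path of $1$-cells gives $\max_Sf_S^2\le2\int_{Q_0}f^2dm+C\ell^{d-1}\nu_f(Q_0)$. So (C4) holds for large $\ell$. ∎

Consider now a sequence of lists $\mathbf g^k$ whose tails $(\mathbf g^k)'$ are fully controlled and whose first parameters $\ell$ tend to infinity. We omit $k$ from the notation for measures. After passing to a subsequence, $B_k$ and $B_k'$ converge to a common limit $B$ with $I\le B\le\kappa I$. By (4.2), $\Phi\to x$ uniformly, $\nu_\Phi(S)\le C\ell^{-d}$ for all $1$-cells $S$, and
$$m\to dx,\qquad\nu_{\Phi_i,\Phi_j}\to B_{ij}\,dx\quad\text{vaguely}.\tag{4.6}$$
Empty lists may be included here, by cutting $Q_0$ into $k^d$ cubes and removing nothing.

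The following lemma is a version of Tartar's method of oscillating test functions.

**Lemma 4.7.** *Let $U$ be a Lipschitz domain whose closure is a finite union of unit grid cubes. Let $f_k\in H^1(\Omega_k\cap U)$ have mean zero and bounded energy. Along a subsequence there is $f\in H^1(U)$ with the following properties.*

1. *$\|f_k\|_{L^2(m)}\to\|f\|_{L^2(U)}$, and $\limsup_k\|f_k-\psi\|_{L^2(m+\nu_\Phi)}\le C\|f-\psi\|_{L^2(U)}$ for all $\psi\in C(\overline U)$.*
2. *$\nu_{f_k,\Phi}\to B\nabla f\,dx$ weakly on $\overline U$, and $\int_UB[\nabla f]\le\liminf_k\nu_{f_k}(U)$.*
3. *Let $W\subset\mathbb R^d$ be open, and suppose that $f_k$ is harmonic in $\Omega_k\cap\overline U\cap W$. Then, for all $\varphi\in C_c^\infty(W)$,*
$$\int_UB\nabla f\cdot\nabla\varphi=0,\qquad\int\varphi\,d\nu_{f_k}\to\int_U\varphi\,B[\nabla f].$$

*Proof.* Let $\bar f_k$ be the step function formed by the averages of $f_k$ on $1$-cells. Extend it to each hole of the first generation by its value on a neighbouring cell. By the second inequality in (4.3), these functions are bounded in the discrete $H^1$ norm. By the discrete Rellich theorem, a subsequence converges in $L^2(U)$ to some $f\in H^1(U)$. The first inequality in (4.3) now gives (1).

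For a continuous vector field $a$ we have
$$2\int a\cdot d\nu_{f_k,\Phi}\le\nu_{f_k}(U)+\sum_{i,j}\int_U a_ia_j\,d\nu_{\Phi_i,\Phi_j}.$$
So every weak limit of $\nu_{f_k,\Phi}$ has the form $J\,dx$, and $\int B^{-1}[J]$ is at most the lower limit of the energies. Test the equation for $\Phi$ with $f_k\varphi(\Phi)$, where $\varphi\in C_c^\infty(U)$. By (1) and (4.6) we obtain $\int\varphi J=-\int fB\nabla\varphi$. Hence $J=B\nabla f$, which proves (2).

For (3), testing the equation for $f_k$ with $\varphi(\Phi)$ gives the equation for $f$. Testing it with $f_k\varphi(\Phi)$ gives
$$\int\varphi(\Phi)\,d\nu_{f_k}=-\int f_k\,\nabla\varphi(\Phi)\cdot d\nu_{f_k,\Phi}\ \longrightarrow\ -\int_Uf\,\nabla\varphi\cdot B\nabla f=\int_U\varphi\,B[\nabla f].$$
To pass to the limit here, replace $f_k$ by a continuous $\psi$ close to $f$. The error is controlled by (1) and the Schwarz inequality. ∎

**Lemma 4.8.** *Suppose in addition that all parameters $\ell_n$ of $\mathbf g^k$ tend to infinity, and that the first box is a translate of a fixed box $T$. Translate it to $T$. Then the functions in (4.4) satisfy*
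$$\nu'_u\to B[\xi+\nabla w_\xi]\,dx\ \text{ vaguely on }\overline{T^c},\qquad\nu'_w(W\setminus T)\to q_B(\xi).$$

*Proof.* Apply Lemma 4.7 to the lists $(\mathbf g^k)'$ on $U=(-R,R)^d\setminus\overline T$, for all large integers $R$. Since $\nu'_w(W\setminus T)\le C$, any limit $w_\infty$ of $w$ modulo constants has square integrable gradient. By part (3) applied to $u$, it solves the exterior problem of Section 3. So $w_\infty=w_\xi$, and the first assertion follows.

Take $\varphi\in C_c^\infty(\mathbb R^d)$ equal to one within distance $2$ of $T$. Then $(1-\varphi(\Phi'))w$ is a test function for $u_0$. Therefore
$$\nu'_w(W\setminus T)=-\nu'_{u_0,\,\varphi(\Phi')w}(W\setminus T)\ \longrightarrow\ -\int_{T^c}B\xi\cdot\nabla(\varphi w_\xi)=q_B(\xi).\qquad∎$$

*Proof of Proposition 4.2.* If the assertion fails, there are lists $\mathbf g^k$ with all $\ell_n\ge k$ such that $(\mathbf g^k)'$ is fully controlled and $\mathbf g^k$ is not controlled. Pass to a subsequence to which Lemmas 4.7 and 4.8 apply. By Lemma 4.6, only (C2) or the bound $B_k\le\kappa I$ can fail.

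If (C2) fails infinitely often, Lemma 4.7 gives a function $f$ of mean zero on one cube or two adjacent cubes with $\int f^2=1$ and $\int|\nabla f|^2\le1$. This is impossible, because the first nonzero Neumann eigenvalue there is at least $\pi^2/4$.

Otherwise there are unit vectors $\xi_k\to\xi$ and $\zeta_k\to\zeta$ with $A_k[\xi_k]>\kappa A_k[\zeta_k]$. Put $P[\eta]=|T|B[\eta]+q_B(\eta)$. By (4.5) and Lemma 4.8,
$$0\ge B_k'[\xi_k]-\kappa B_k'[\zeta_k]>\ell^{-d}\bigl(P[\xi]-\kappa P[\zeta]+o(1)\bigr).$$
This gives both $P[\xi]\le\kappa P[\zeta]$ and $B[\xi]=\kappa B[\zeta]$. The equality forces $B\xi=\kappa\xi$ and $B\zeta=\zeta$. The inequality then reads $q_B(\xi)\le\kappa q_B(\zeta)$, contrary to Lemma 3.1. ∎

*Proof of Theorem 2.1(1).* By Proposition 4.2 and Lemma 4.3, the kernels $p^N$ satisfy $\mathrm{HK}(\Psi_N)$ and Hölder estimates, uniformly in $N$. By Lemma 4.6, $\tau_n/\tau_{n-1}=1+O(\ell_n^{-d})$. The Arzelà–Ascoli theorem and a diagonal argument give a subsequence along which the kernels and every $\tau_n$ converge.

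Symmetry, conservativeness, the Chapman–Kolmogorov equation and the estimates pass to the limit. The limit is thus a conservative Feller kernel, and the off-diagonal bound gives continuity of paths. Its Dirichlet form is therefore regular and strongly local. ∎

## 5. Index of the limit forms

From now on the $\ell_n$ are large enough for Proposition 4.2. Let $Q$ be an $n$-cell in $Q_0$ and let $N\ge n$. Let $\Phi_n$ denote the rescaled harmonic coordinates of the tail $(g_{n+1},\dots,g_N)$, as in the proof of Lemma 4.3. All maps below take values in $\mathbb R^k$ with $k\le d+1$.

We call a map $u$ on $K_N\cap Q$ *$\varepsilon$-affine on $Q$* if it is harmonic in the interior of $Q$ and
$$\nu^N_{u-\Xi\Phi_n}(Q)\le\varepsilon\,\nu^N_u(Q)$$
for some $k\times d$ matrix $\Xi$. We write $3Q$ for the open concentric cube of three times the side.

**Lemma 5.1.** *For every $\varepsilon>0$ there is $\ell(\varepsilon)$ with the following property. Let $N>n$ and $\ell_{n+1}\ge\ell(\varepsilon)$. Let $Q$ be an $n$-cell, and let $u$ be harmonic in $K_N\cap3Q$ with*
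$$\nu^N_u(3Q)\le4\cdot3^{d+1}\,\nu^N_u(Q).\tag{5.1}$$
*Then at least half of $\nu^N_u(Q)$ is carried by $(n+1)$-cells that lie in the interior of $Q$ and on which $u$ is $\varepsilon$-affine.*

*Proof.* Suppose there are counterexamples with $\ell=\ell_{n+1}\to\infty$. Rescale so that $Q=Q_0$ and $\nu_u(Q_0)=1$. The $n$-cells in $3Q$ form a rectangular block, or a cube with one rectangular block removed. So we may assume that their union is the closure of a fixed Lipschitz domain.

By Lemma 4.7(3), along a subsequence $\nu_u$ converges vaguely on $3Q_0$ to an absolutely continuous measure. We may assume that the first hole shrinks to a point. Hence there is $\delta>0$ such that, for large $\ell$, the $2\delta$-neighbourhoods of this hole and of $\partial Q_0$ together carry energy less than $1/4$.

Let $S$ be a $1$-cell at distance at least $\delta$ from both sets. Lemma 4.4 for $\Omega'$, with $R$ comparable to $\delta\ell$, gives
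$$\min_\Xi\nu_{u-\Xi\tilde\Phi}(S)\le C_\delta\,\ell^{-2-d}.$$
Those of these cells on which $u$ is not $\varepsilon$-affine therefore carry energy at most $C_\delta\ell^{-2}/\varepsilon$. This is less than $1/4$ for large $\ell$, a contradiction. ∎

**Lemma 5.2.** *There are $\varepsilon_0,c_0\in(0,1)$, depending only on $d$ and $b$, such that the following holds if all $\ell_n$ exceed a constant depending only on $d$ and $b$. Let $N>n$, $k\in\{1,2\}$ and $a>0$. Let $u=(u_i)_{i\le k}$ be $\varepsilon_0$-affine on an $n$-cell $Q$, with*
$$|\nu^N_{u_i,u_j}(Q)-a\delta_{ij}|\le\varepsilon_0a .$$
*Then some $(n+1)$-cell $S\subset Q$ satisfies*
$$\nu^N_{u_1}(S)\ge(1+c_0)\,a\,\ell_{n+1}^{-d}\qquad\text{and, if }k=2,\qquad\nu^N_{u_2}(S)\le(1-c_0)\,a\,\ell_{n+1}^{-d}.$$

*Proof.* Suppose there are counterexamples in which $\varepsilon_0,c_0\to0$ and all $\ell_n\to\infty$. Rescale so that $Q=Q_0$ and $a=1$, and pass to a subsequence as in Lemma 4.8. Then $u_i=\xi_i\cdot\Phi+v_i$ with $\nu_{v_i}(Q_0)\to0$, where the fixed vectors $\xi_i$ satisfy $\xi_i\cdot B\xi_j=\delta_{ij}$. If $k=1$, choose any $\xi_2$ that completes such a pair.

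We first show that $v_i$ is negligible at the scale of the hole. Put $v=\ell v_i(\cdot/\ell)$ and $W=(0,\ell)^d$. Then $v$ is harmonic in $(\Omega'\setminus T)\cap W$ and has energy $o(\ell^d)$. Let $v_0$ be harmonic in $\Omega'\cap W$ with the same values on $\partial W$. By (4.1) and the Dirichlet principle, $\nu'_{v_0}(W)=o(\ell^d)$.

The box $T$ is at distance at least $\ell/4$ from $\partial W$. So by Lemma 4.4 the energy of $v_0$ tends to zero on every unit cell at bounded distance from $T$. By Lemma 4.5 the same holds for $v$.

Let $S_*$ be the cube given by Lemma 3.2, and let $S$ be the corresponding $1$-cell. By Lemma 4.8,
$$\ell^d\,\nu_{u_i}(S)\ \longrightarrow\ \int_{S_*}B[\xi_i+\nabla w_{\xi_i}]\,dx .$$
The limit is greater than one for $i=1$ and less than one for $i=2$. This is a contradiction. ∎

Take $\ell_0\ge\ell(\varepsilon_0)$ large enough for Lemma 5.2; it will be enlarged once more below. Fix a limit form, and let $N\to\infty$ along the subsequence defining it. Let $P_t$ and $\mathcal L$ be its semigroup and generator.

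Let $\mathcal D$ be the span of the functions $P_th$ with $t>0$ and $h\in C(Q_0)$. It is dense in $\mathcal F$ and in $C(K)$. For $f=\sum_jP_{t_j}h_j\in\mathcal D$, put $f^N=\sum_jP^N_{t_j}h_j$.

The functions $f^N$ are equicontinuous and converge uniformly on $K$ to $f$. In the same sense $\mathcal L^Nf^N\to\mathcal Lf$, with a uniform bound on $K_N$. Indeed, $\partial_t^2P_t^Nh$ is uniformly bounded for $t$ away from zero, by the spectral theorem and the bound on $p^N$. The identity
$$\int\varphi\,d\nu_f=\int(f^2\mathcal L\varphi-2f\varphi\,\mathcal Lf)\,d\mu\qquad(f,\varphi\in\mathcal D)$$
and its analogue on $K_N$ then show that
$$\nu^N_{f^N}\to\nu_f\quad\text{weakly}.\tag{5.2}$$
By polarization the same holds for mutual energy measures.

For a compact set $E\subset K$, let $E_n$ be its closed $2\sqrt d\,L_n^{-1}$-neighbourhood.

**Proposition 5.3.** *Let $f\in\mathcal D^k$, and let $E\subset K$ be compact with $\nu_f(E)>0$. Suppose that $\ell_n\ge\ell(\varepsilon)$ for all large $n$. Then for all large $n$, and all $N$ large depending on $n$, there is a family $\mathcal S$ of $(n+1)$-cells with the following properties. Each $S\in\mathcal S$ lies in the interior of an $n$-cell meeting $E$, and there are maps $u_S$, $\varepsilon$-affine on $S$, such that*
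$$\sum_{S\in\mathcal S}\nu^N_{u_S}(S)\ge\frac{\nu_f(E)}8,\qquad\sum_{S\in\mathcal S}\nu^N_{f^N-u_S}(S)\le C_f\,4^{-n}.\tag{5.3}$$

*Proof.* For an $n$-cell $Q$, let $u_Q$ be the harmonic replacement of $f^N$ in $K_N\cap3Q$, and put $v=f^N-u_Q$. Then
$$\nu^N_v(3Q)=-2\int v\cdot\mathcal L^Nf^N\,dm^N\le C_f\,m^N(Q)^{1/2}\|v\|_{L^2(m^N)} .$$
Since $v$ vanishes outside $3Q$, (PI) on a larger ball gives $\|v\|^2_{L^2(m^N)}\le C\Psi_N(L_n^{-1})\,\nu^N_v(3Q)$. Also $\Psi_N(L_n^{-1})\le2^nL_n^{-2}\le4^{-n}$. Hence
$$\sum_Q\nu^N_{f^N-u_Q}(3Q)\le C_f\,4^{-n}.$$

The $n$-cells meeting $E$ cover a neighbourhood of $E$ in $K_n$. Their triples lie in $E_n$ and overlap at most $3^d$ times, and $\nu_f(E_n)\downarrow\nu_f(E)$. By (5.2), for large $n$ and then large $N$,
$$\sum_{Q\cap E\ne\emptyset}\nu^N_{u_Q}(Q)\ge\tfrac12\nu_f(E),\qquad\sum_{Q\cap E\ne\emptyset}\nu^N_{u_Q}(3Q)\le3^{d+1}\nu_f(E).$$
The cells that satisfy (5.1) thus contribute at least $\nu_f(E)/4$ to the first sum. Apply Lemma 5.1 to each of them, and let $u_S$ be the restriction of $u_Q$ to $S$. ∎

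**Corollary 5.4.** *For $f\in\mathcal D^k$, the measure $\nu_f$ does not charge the boundary of any cell. Consequently $\nu^N_{f_i^N,f_j^N}(Q)\to\nu_{f_i,f_j}(Q)$ for every cell $Q$.*

*Proof.* Suppose that a compact subset $E$ of a grid hyperplane has $\nu_f(E)>0$. Let $F_n$ be the union of all $(n+1)$-cells lying in the interior of an $n$-cell that meets $E$. For large $n$, this is a closed subset of $E_n\setminus E$. Proposition 5.3 with $\varepsilon=\varepsilon_0$ and (5.2) give
$$\nu_f(F_n)\ge\nu_f(E)/16-C_f4^{-n}.$$
This contradicts $\nu_f(E_n\setminus E)\to0$. ∎

*Proof of Theorem 2.1(2).* Since $\mathcal D$ is dense and $f\mapsto\nu_f$ is continuous in total variation, it suffices to treat functions in $\mathcal D$. We prove the two assertions together. Let $G$ be one of the following $2\times2$ matrices of measures:
$$G=(\nu_{f_i,f_j})_{i,j=1}^2\ \text{ with }f\in\mathcal D^2,\qquad\text{or}\qquad G=\operatorname{diag}(\nu_f,\mu)\ \text{ with }f\in\mathcal D .$$
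Put $\lambda=\operatorname{tr}G$ and $Z=dG/d\lambda$. In both cases we must show that $\det Z=0$ $\lambda$-a.e.

Let $Z_n=G(Q)/\lambda(Q)$ on each $n$-cell $Q$ with $\lambda(Q)>0$. Cell boundaries are $\lambda$-null, so $\{Z_n\}$ is a bounded martingale converging to $Z$. In particular,
$$\sum_n\int|Z_{n+1}-Z_n|^2d\lambda<\infty.\tag{5.4}$$

Fix $\delta>0$, small in terms of $\varepsilon_0$ and $c_0$, and enlarge $\ell_0$ so that $b^d\ell_0^{-d}\le\delta$. Suppose that $\det Z>0$ on a set of positive measure. Choose a positive definite matrix in the essential range of $Z$. Apply to $f$ a linear map that turns this matrix into a multiple of the identity; in the second case this means multiplying $f$ by a constant. After this change there is a compact set $E$ with $\nu_f(E)>0$ on which $|Z-I/2|<\delta$.

Consider only those $n$ for which $\ell:=\ell_{n+2}$ satisfies $\ell^d\le2^n$. The other indices contribute a finite amount to $\sum\ell_{n+2}^{-d}$, so the sum over these $n$ still diverges. Take $\mathcal S$ from Proposition 5.3 with $\varepsilon=\varepsilon_0$, and discard two kinds of cells.

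* Discard $S$ if $\lambda(S)=0$, or if $|Z_{n+1}-I/2|>2\delta$ on $S$. The total $\lambda$-measure of all such cells in $E_n$ tends to zero, because $\lambda(E_n\setminus E)\to0$ and $Z_n\to Z$. By Corollary 5.4 and the second estimate in (5.3), their contribution to the first sum in (5.3) also tends to zero, provided $N$ is large depending on $n$.
* Discard $S$ if $\nu^N_{f^N-u_S}(S)>\delta^2\ell^{-d}\nu^N_{u_S}(S)$. These cells contribute at most $C_f\delta^{-2}\ell^d4^{-n}\le C_f\delta^{-2}2^{-n}$.

For large $n$, the remaining cells contribute at least $\nu_f(E)/16$.

Let $S$ be a remaining cell and put $a=\lambda(S)/2$. For fixed $n$ only finitely many cells of generations $n+1$ and $n+2$ occur. So we may take $N$ so large that, on $S$ and on its $(n+2)$-cells, the energy matrices of $f^N$ and $f$ differ by at most $\delta a\ell^{-d}$. The energy matrix of $u_S$ on $S$ is then within $C\delta a$ of $aI$. This has two consequences. The remaining cells have total $\lambda$-measure at least $\nu_f(E)/32$, and Lemma 5.2 applies to each of them.

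Let $S_1\subset S$ be the $(n+2)$-cell given by that lemma. The error $f^N-u_S$ has energy at most $C\delta^2a\ell^{-d}$ on $S$. By the triangle inequality for square roots of energies,
$$G_{11}(S_1)\ge(1+c_0-C\delta)\,a\ell^{-d},\qquad G_{22}(S_1)\le(1+C\delta)\,a\ell^{-d}.$$
When $G_{22}=\mu$, the second inequality follows instead from $\mu(S_1)=\mu(S)/(\ell^d-|T_{n+2}|)$.

For small $\delta$ we conclude that $\lambda(S_1)\ge\ell^{-d}\lambda(S)/2$ and that $|Z_{n+2}-Z_{n+1}|\ge c_0/10$ on $S_1$. Summing over the remaining cells gives
$$\int|Z_{n+2}-Z_{n+1}|^2d\lambda\ge c\,\nu_f(E)\,\ell_{n+2}^{-d}$$
for all large $n$ under consideration, with $c>0$ independent of $n$. This contradicts (5.4).

Thus the index is at most one, and $\nu_f\perp\mu$ for all $f$. The form is nonzero by (PI), so its index equals one. ∎

*Proof of Theorem 2.1(3).* Now $\Psi(r)\asymp r^2$, so $\mu$ is minimal energy-dominant by Theorem 2.2. Moreover, $\mu$ is a multiple of Lebesgue measure on $K$, and $V(x,r)\asymp r^d$ for $r\le1$.

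By Lemma 4.6, the normalizing constants $\sigma$ of the sets $K_N$ are bounded below by $\prod_n(1-C\ell_n^{-d})>0$. Hence $h(x)=\xi\cdot x$ has bounded energy on $K_N$. It follows that
$$\sup_{t>0}t^{-1}\langle h-P_th,h\rangle=\sup_{t>0}\lim_Nt^{-1}\langle h-P^N_th,h\rangle<\infty ,$$
so $h\in\mathcal F$. By (PI) for the limit form,
$$\nu_h(B(x,Cr))\ge cr^{-2}\int_{B(x,r)}(h-h_{B(x,r)})^2d\mu\ge c|\xi|^2V(x,r).$$
Differentiating, we get $d\nu_h/d\mu\ge c|\xi|^2$ almost everywhere, simultaneously for all rational $\xi$. The pointwise index is therefore at least $d$.

Suppose that it exceeds $d$ on a set of positive measure. Then there are $f\in\mathcal D^{d+1}$, $\delta>0$ and a compact set $E$ with $\nu_f(E)>0$ such that
$$Z=\bigl(d\nu_{f_i,f_j}/d\nu_f\bigr)_{i,j}\ge2\delta I\quad\text{on }E .$$
Since $\ell_n\to\infty$, Proposition 5.3 applies with any $\varepsilon>0$. Discarding cells as in the preceding proof, we find for large $n$ and $N$ a cell $S\in\mathcal S$ such that
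$$\nu^N_{f^N-u_S}(S)\le\varepsilon\,\nu^N_{u_S}(S),\qquad\nu^N_{\eta\cdot f^N}(S)\ge\tfrac\delta2\,\nu^N_{f^N}(S)>0\quad\text{for all unit vectors }\eta\in\mathbb R^{d+1}.$$
The matrix $\Xi$ associated with $u_S$ has only $d$ columns, so some unit vector $\eta$ is orthogonal to all of them. For this $\eta$,
$$\nu^N_{\eta\cdot f^N}(S)\le4\varepsilon\,\nu^N_{u_S}(S)\le C\varepsilon\,\nu^N_{f^N}(S).$$
This is a contradiction when $\varepsilon$ is small compared with $\delta$. ∎

**Remark 5.5.** (i) Suppose that $|K|=0$. By Theorem 2.1(2) and [H10, Proposition 2.7 and Section 3], there is a dense set of $g\in\mathcal F$ such that every martingale additive functional of finite energy is a stochastic integral with respect to the single martingale $M^{[g]}$.

(ii) A constant sequence of generators gives a self-similar carpet of measure zero, whose symmetry group may be trivial. Its volume and time exponents are within $O(\ell^{-d})$ of $d$ and $2$, while its martingale dimension is one.
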